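# A priori $L^\infty$ estimates for 2D compressible Navier–Stokes equations with arbitrary constant viscosities and large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite energy weak solutions of the isentropic compressible Navier–Stokes equations on $\mathbb T^2$, with pressure $\rho^\gamma$, $\gamma>1$, and arbitrary constant viscosities. We prove that every such solution satisfies $\rho\in L^q_tL^\infty_x$ for all $q<\gamma-1$, and $u\in L^p_tC^\alpha_x$ for all $p<2$ and some $\alpha>0$. The bounds depend on the solution only through its energy. Vacuum is allowed, the initial density may be unbounded, and the bulk viscosity need not be large. The density estimate contains the classical higher integrability estimate of Lions, and it is false for $q>\gamma-\frac12$.

## 1. Introduction

We consider the isentropic compressible Navier–Stokes system on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$,
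$$
\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=Lu:=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,\end{cases}\tag{1.1}
$$
for the density $\rho\ge0$ and the velocity $u$. We assume that
$$
P=\rho^\gamma,\qquad \gamma>1,\qquad \mu>0,\qquad \nu:=2\mu+\lambda>0.\tag{1.2}
$$
The total mass and the constant in the pressure law are normalized to one.

Global weak solutions with large data were constructed by Lions [15] and Feireisl–Novotný–Petzeltová [9]; see also [7]. Their regularity is open, and the obstruction is the upper bound of the density [3, 18]. Such a bound is known in three situations.

- The data are small in a suitable sense, as in Hoff [12].
- The bulk viscosity grows with the density, $\lambda=\rho^\beta$. This line began with Vaigant–Kazhikhov [19] for $\beta>3$. It has reached $\beta>4/3$ in [13], $\beta>1$ in [6] and $\beta=1$ in [5].
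- The constant $\nu$ exceeds a threshold depending on the data, as in Danchin–Mucha [2]. In this regime Liu–Zhang [16] repaired the $\nu$-independent time-weighted estimates and obtained a rate for the incompressible limit. Pescatore–Violini [17] proved uniqueness for general pressure laws.

For general data and fixed constant viscosities, the best a priori information on the size of the density has been, to our knowledge, the energy bound together with the estimate
$$
\rho\in L^j_{\rm loc}(dx\,dt),\qquad j<2\gamma-1,\tag{1.3}
$$
of [15, 9]. Our purpose is to estimate $\|\rho(t)\|_{L^\infty}$ itself, without the largeness of $\nu$ on which [2, 16] rely.

Write $\omega=\nabla^\perp\cdot u$ for the vorticity and $F=\nu\operatorname{div}u-(P-\overline P)$ for the effective viscous flux, where the bar denotes the spatial mean. Put
$$
a(u,\phi)=\int\big(\mu(\nabla^\perp\!\cdot u)(\nabla^\perp\!\cdot\phi)+\nu\operatorname{div}u\operatorname{div}\phi\big)dx,\qquad E(t)=\int\Big(\frac{\rho|u|^2}2+\frac{P}{\gamma-1}\Big)dx .
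$$
As in [9], a *finite energy weak solution* on $(0,T)$, $0<T\le\infty$, with energy at most $E_0$, is a pair $(\rho,u)$ with the following properties.

1. $\rho\ge0$, $\int\rho\,dx=1$, $u\in L^2_{\rm loc}([0,T);H^1)$, and $E(t)\le E_0$ for a.e. $t$.
2. System (1.1) holds in distributions. So does
$$
b(\rho)_t+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0\tag{1.4}
$$
for every $b\in C^1[0,\infty)$ that is constant for large arguments.
3. $E'+a(u,u)\le0$ in distributions on $(0,T)$.

Set
$$
\mathcal D=1+a(u,u),\qquad X=\|u\|_{W^{1,4}}^2+\|\nabla F\|_{L^2}^2+\|\nabla\omega\|_{L^2}^2\in[0,\infty].
$$
For $M\ge2$, we call a time $t_1$ *$M$-good* if $[t_1-1/M,t_1+1/M]\subset(0,T)$ and
$$
\frac1{2\tau}\int_{t_1-\tau}^{t_1+\tau}\mathcal D\,dt\le M\qquad\text{for all }0<\tau\le1/M.\tag{1.5}
$$
We first state a time-weighted estimate. It assumes no bound on the density beyond the energy.

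**Proposition 1.1.** *Let $1/\gamma<s<1$. There are constants $C_0,K_1\ge1$, depending only on $s,\gamma,\mu,\nu,E_0$, with the following property. For every finite energy weak solution, every $M\ge2$ and almost every $M$-good time $t_1$,*
$$
\|P(t_1+\tau)\|_{L^\infty}\le\frac{C_0}\tau,\qquad \int_{t_1+\tau/2}^{t_1+\tau}X\,dt\le\tau^{-4}\tag{1.6}
$$
*whenever $0<\tau\le\tau_M:=K_1^{-1}M^{-1/(1-s)}$.*

The times that are not $M$-good have measure $O(1/M)$. This leads to our main result.

**Theorem 1.1.** *Assume (1.2), and let $0<q<\gamma-1$ and $1\le p<2$. There are positive constants $k_0,\alpha,\kappa,C$, depending only on $q,p,\gamma,\mu,\nu,E_0$, such that every finite energy weak solution on $(0,T)$ satisfies*
$$
\int_0^T\big(\|\rho(t)\|_{L^\infty}-k_0\big)_+^q\,dt\le C.\tag{1.7}
$$
*Moreover, for every interval $J\subset(0,T)$ of length at most one,*
$$
\int_J\Big(\|\rho\|_{L^\infty}^q+\|u\|_{C^\alpha}^p+\|\nabla F\|_{L^2}^\kappa+\|\nabla\omega\|_{L^2}^\kappa\Big)dt\le C.\tag{1.8}
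$$

**Remark 1.1.** In the plane, (1.1) is invariant under
$$
(\rho,u)\mapsto(k\rho,\;k^{(\gamma-1)/2}u)(k^\gamma t,\;k^{(\gamma+1)/2}x).
$$
The integrals $\int\|\rho\|_{L^\infty}^q dt$ and $\int\|u\|_{L^\infty}^p dt$ scale like the energy exactly when $q=\gamma-1$ and $p=2$. Since $\int\rho^{\gamma+q}dx\le C\|\rho\|_{L^\infty}^q$, Theorem 1.1 implies (1.3). It is a compressible counterpart of the bound $u\in L^1_tL^\infty_x$ for three-dimensional Leray solutions [10].

**Remark 1.2.** The density estimate is false for $q>\gamma-\frac12$. Take $u_0=0$. Let $\rho_0$ equal a large number $k$ on a disc of radius $\ell=k^{-\gamma/2}$, and a constant elsewhere. The energy is bounded independently of $k$. Let $\chi$ be a cutoff equal to one on this disc and supported in its double, and put $m=\int\rho\chi^2dx$. Then $|m'|\le C\ell^{-1}\sqrt m$. Hence $\|\rho(t)\|_{L^\infty}\ge ck$ for $t\le ck^{1/2-\gamma}$.

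**Remark 1.3.** Since $u\in L^1_tC_x$, every point lies on a particle path. Vacuum also cannot be filled instantly: if $\rho(t_0)=0$ on $B(x_0,\ell)$, then $\rho(t)=0$ on $B(x_0,\ell-C(t-t_0)^{1-1/p})$ for $0\le t-t_0\le1$. To see this, test the mass equation with a nonincreasing function of $|x-x_0|+\int_{t_0}^t\|u\|_{L^\infty}$. Persistence of vacuum was shown in [2] for large $\nu$.

**Remark 1.4.** We do not prove global regularity. Theorem 1.1 applies to a strong solution up to its maximal time $T$. If $T<\infty$, it gives $\liminf_{t\uparrow T}(T-t)^{1/q}\|\rho(t)\|_{L^\infty}=0$, but it does not exclude slower blow-up. The endpoint exponents and the case $\gamma=1$ are also left open.

Let us describe the proof. Combining a maximal function of the dissipation with a smallness criterion is an idea from the incompressible theory [14, 10, 20]. There the dissipation controls the only unknown. Here it does not directly control the density, and three further arguments are needed.

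First, a large dense region can stay almost at rest for much longer than the viscous relaxation time $1/P$. A bound on the dissipation at one time scale therefore does not suffice. In Section 3 we use the test function of Lions [15], localized at a length determined by the volume of the dense region. Iterating over time scales shows that this volume is small near a good time.

Second, the estimates of Hoff and Desjardins cannot be performed on an arbitrary weak solution. In Section 4 we perform them on a Galerkin approximation of the effective velocity (see [11]) with truncated pressure. We then transfer them to $u$ by a relative energy inequality (see [8]). The discarded part of the pressure has a favourable sign. This makes the density bounded near almost every time, without a useful bound.

Third, we make that bound quantitative. In Section 5 we use the damped transport equation for $\nu\log\rho+\Delta^{-1}\operatorname{div}(\rho u)$ from [15, 19, 3], keeping only the high frequencies of the second term. The low frequencies are controlled by Section 3. The resulting bound is independent of the initial size of the density.

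Section 2 collects the tools used in these three steps.

## 2. Preliminaries

We write $\|\cdot\|_j$ for the norm of $L^j(\mathbb T^2)$, $\gamma'=\gamma/(\gamma-1)$ and $\dot g=g_t+u\cdot\nabla g$. Integrals without a differential are taken over $\mathbb T^2$. The operator $\Delta^{-1}$ acts on $g-\overline g$ and returns a function of mean zero. We fix $s\in(1/\gamma,1)$ and set
$$
\varepsilon=(s-1/\gamma)/6.
$$
Unless stated otherwise, constants depend only on $s,\gamma,\mu,\nu,E_0$.

We use the standard representatives for which $\rho\in C((0,T);L^1)$ and $\rho u$ is weakly continuous in $L^{2\gamma/(\gamma+1)}$; see [7, Chapter 4]. We redefine $E$ on a null set so that $E(t)+\int_0^ta(u,u)$ is nonincreasing and right-continuous. A time $t$ is *admissible* if $u(t)\in H^1$, $(\rho u)(t)=\rho(t)u(t)$, and $E(t)$ equals its defining integral. Almost every time is admissible.

**Lemma 2.1.** *For a.e. $t$ we have $\|u\|_{H^1}^2\le C\mathcal D$. The times in $(0,T)$ that are not $M$-good have measure at most $C/M$.*

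*Proof.* The first claim is the weighted Poincaré inequality $\|u\|_{H^1}\le C(\|\sqrt\rho u\|_2+\|\nabla u\|_2)$. It holds because $\int\rho=1$ and $\int\rho^\gamma\le C$; see [7, Lemma 3.2]. The second follows from $\int_0^Ta(u,u)\,dt\le E_0$ and the Hardy–Littlewood maximal inequality. $\square$

Sobolev embedding and interpolation give
$$
\|u\|_{C^\alpha}\le C_\alpha\|u\|_{H^1}^{1-2\alpha}\|u\|_{W^{1,4}}^{2\alpha},\qquad0<\alpha\le\tfrac12.\tag{2.1}
$$
For $0<r\le1$ let $S_r=e^{r^2\Delta}$. Then
$$
\|\nabla^nS_rg\|_\infty\le Cr^{-n-2/j}\|g\|_j,\qquad(1-S_r)\nabla\Delta^{-1}=-\int_0^{r^2}\nabla e^{\ell\Delta}\,d\ell.\tag{2.2}
$$
For a function $b$ with $b(z)=O(z^\gamma)$ near $0$, put
$$
\widehat b(z)=z\int_0^z\frac{b(y)}{y^2}\,dy,\qquad\widetilde b(z)=zb'(z)-b(z).
$$
For example, $\widehat P=P/(\gamma-1)$. We omit the argument $\rho$ from now on.

**Lemma 2.2.** *Let $b\in C^1[0,\infty)$ be constant for large arguments and $O(z^\gamma)$ near $0$. Let $Z=\mathcal Tb$, where $\mathcal T$ is $\nabla\Delta^{-1}$ or $(1-S_r)\nabla\Delta^{-1}$. Then*
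$$
\frac d{dt}\int\widehat b=-\int b\operatorname{div}u,\qquad\dot Z=[u_j,\partial_j\mathcal T]b-\mathcal T(\widetilde b\operatorname{div}u).\tag{2.3}
$$
*If $U=Z+v$, where $v$ is a trigonometric polynomial with coefficients in $H^1$ in time, then*
$$
\frac d{dt}\int\rho u\cdot U=\int\rho u\cdot\dot U-a(u,U)+\int P\operatorname{div}U,\qquad\frac d{dt}\int\frac{\rho|U|^2}2=\int\rho U\cdot\dot U.\tag{2.4}
$$

*Proof.* The function $\widehat b$ is affine for large arguments, and $z\widehat b'-\widehat b=b$. So (2.3) follows from (1.4) and the mass equation. Locally in time, $U\in L^\infty W^{1,j}$ and $U_t\in L^2L^j$ for all $j<\infty$, and $\operatorname{div}U$ is bounded. Also $\rho u\in L^\infty L^{2\gamma/(\gamma+1)}$ and $\rho|u|^2\in L^1L^i$ for $i<\gamma$. We may therefore test (1.1) with mollifications of $U$ and $|U|^2/2$ and pass to the limit. The pressure term converges by dominated convergence. $\square$

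We also need the commutator estimate of Coifman–Meyer [1], in the periodic form used in [3, 13]:
$$
\big\|[\phi,\partial_i\partial_j\Delta^{-1}]g\big\|_{W^{1,c}}\le C\|g\|_{a_1}\|\nabla\phi\|_{a_2},\qquad1<a_1,a_2<\infty,\quad\frac1c=\frac1{a_1}+\frac1{a_2}<1.
$$
Sobolev embedding then gives the following.

**Lemma 2.3.** *Let $|\widetilde g|\le C|g|$ and $\mathcal C[\phi]=[\phi_j,\partial_j\nabla\Delta^{-1}]g-\nabla\Delta^{-1}(\widetilde g\operatorname{div}\phi)$. If $2<n<\infty$, $1<a_1,a_2<\infty$ and $\frac1{a_1}+\frac1{a_2}=\frac12+\frac1n$, then*
$$
\|\mathcal C[\phi]\|_n\le C\|g\|_{a_1}\|\nabla\phi\|_{a_2}.
$$

## 3. The volume of the dense region

This section does not use the energy inequality, apart from the bound $E\le E_0$.

**Proposition 3.1.** *Let $K_1$ be large enough. Suppose that $t_1$ is $M$-good, $K\ge K_1M^{1/(1-s)}$ and $K^{-1-\varepsilon/4}\le\tau\le K^{-1}$. Then*
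$$
\sup_{|t-t_1|\le\tau}\big|\{x:P(x,t)>K\}\big|\le CM\tau^2.\tag{3.1}
$$
*In particular, $P(t_1)\in L^2$.*

*Proof.* Let $k$ be large, and assume that
$$
K=k^\gamma,\qquad M\le K^{1-s},\qquad\delta=K^{-\varepsilon}.
$$
Then $kM\le\delta^6K$. Set $I_\tau=[t_1-\tau,t_1+\tau]$ and
$$
f_k=\frac\rho k\,\mathbf 1_{\{\rho>k\}},\qquad\Phi(k,\tau)=\frac1{2\tau}\int_{I_\tau}\int f_k^\gamma\,dx\,dt.
$$
Fix a smooth nondecreasing function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $b_k$ be its value at $\rho/k$. Then $f_{4k}\le\widehat{b_k}\le f_k$.

**Step 1. From time averages to suprema.** By (2.3) and (1.5), the oscillation of $\int\widehat{b_k}$ on $I_\tau$ is at most $C\tau(M\Phi(k,\tau))^{1/2}$. Hence
$$
\sup_{I_\tau}\int f_{4k}\le C\big(\Phi(k,\tau)+M\tau^2\big),\qquad\tau\le1/M.\tag{3.2}
$$

**Step 2. One improvement.** Suppose that
$$
(\delta K)^{-1}\le\tau\le\delta^2/M,\qquad\Phi(k,2\tau)\le M\tau^2.\tag{3.3}
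$$
We claim that
$$
\Phi(8k,\tau)\le C\delta\,\Phi(k,2\tau)+C\delta^4M\tau^2.\tag{3.4}
$$

Write $b=b_{4k}$, $f=f_{4k}$ and $A=\{\rho>4k\}$. By (3.2), on $I_{2\tau}$ we have
$$
|A|\le\int f\le W:=CM\tau^2,\qquad K^{-2}\le W\le C\delta^4.
$$
Choose $r=W^{1/2}/\delta\le1$, and put $S=S_r$, $\mathcal T=(1-S)\nabla\Delta^{-1}$ and $Z=\mathcal Tb$. Lemma 2.2 gives
$$
\int Pb=\frac d{dt}\Big(\int\rho u\cdot Z-\nu\int\widehat b\Big)-\int\rho u\cdot\dot Z+\int(P-\nu\operatorname{div}u)\,Sb.\tag{3.5}
$$

We have $Sb\ge0$, $\int Sb=\int b$ and $\|Sb\|_\infty\le Cr^{-2}W\le C\delta^2$. Splitting at $\rho=k$, we get
$$
\int P\,Sb\le K\int b+C\delta^2K\int f_k^\gamma .
$$
By the Cauchy–Schwarz inequality,
$$
\nu\Big|\int\operatorname{div}u\,Sb\Big|\le C\delta\Big(\mathcal D\int b\Big)^{1/2}\le K\int b+C\delta^2\frac{\mathcal D}K .
$$
Since $P\ge4K$ wherever $b\ne0$, the two terms $K\int b$ are absorbed by $\frac12\int Pb$.

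For the inertial terms we use three bounds, all uniform in $r$. By (2.2), $\mathcal T$ has norm at most $Cr$ on every $L^j$. The operator $\nabla\mathcal T$ is bounded on $L^j$ for $1<j<\infty$. Finally, $\mathcal T$ is bounded from $L^2$ to $H^1$.

Since $\int f^\gamma\le C$ and $W\ge K^{-2}$, interpolation allows us to fix $1<i<i_1<2$, close to $1$, such that
$$
\|f\|_{i_1}+\|\mathbf 1_A\|_{i_1}\le C\delta^{-1}W,\qquad\|\mathbf 1_A\|_{2i/(2-i)}\le C\delta^{-1}W^{1/2}.
$$
Now $\|u\|_j\le C_j\mathcal D^{1/2}$ for all $j<\infty$, and $|\widetilde b|\le C\mathbf 1_A$. Using (2.3) and $W^{1/2}\le r$, we find
$$
\|Z\|_\infty\le Cr,\qquad\|Z\|_i\le C\delta^{-1}rW,
$$
$$
\|\dot Z\|_i\le C\delta^{-1}rW^{1/2}\mathcal D^{1/2},\qquad\|\dot Z\|_j\le C_j\mathcal D^{1/2}\quad(j<\infty).
$$
Since $\rho\le4k(1+f)$, Hölder's inequality yields
$$
\int\rho|u||Z|\le C\delta^{-1}krW\mathcal D^{1/2},\qquad\int\rho|u||\dot Z|\le C\delta^{-1}krW^{1/2}\mathcal D .
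$$
By (1.5), the average over $I_{2\tau}$ of $\tau^{-1}\int\rho|u||Z|+\int\rho|u||\dot Z|$ is therefore at most
$$
C\delta^{-1}krW^{1/2}M=C\delta^{-2}kMW\le C\delta^4KW.
$$

Multiply (3.5) by a time cutoff that equals $1$ on $I_\tau$ and is supported in $I_{2\tau}$, and integrate. Since $Pb\ge Kf_{8k}^\gamma$ and $\widehat b\le f_k^\gamma$, we obtain
$$
K\Phi(8k,\tau)\le C\big(\tau^{-1}+\delta^2K\big)\Phi(k,2\tau)+C\delta^2M/K+C\delta^4KW.
$$
This proves (3.4), because $\tau^{-1}\le\delta K$.

**Step 3. Iteration over time scales.** Put $\tau_0=K^{-s/3}/M$ and $\tau_*=(\delta K)^{-1}$. We apply Step 2 a bounded number of times, at the levels $k,8k,64k,\dots$, with $\tau_*\le\tau\le\tau_0$. Since $s/3>2\varepsilon$, the first condition in (3.3) holds at all these levels when $K$ is large. The energy bound starts the iteration:
$$
\Phi(k,2\tau_0)\le C/K\le K^{-1+s/3}\le M\tau_0^2 .
$$

Suppose that $\Phi(k',2\tau)\le M\tau^2$ at one of these levels $k'$, and let $\delta^{1/4}\tau\le\tau'\le\tau/2$. Then (3.4) gives
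$$
\Phi(8k',2\tau')\le\frac\tau{2\tau'}\,C\delta M\tau^2\le M\tau'^2 .
$$
Since $K^{3\varepsilon}\le\tau_0/\tau_*\le K$, we reach $\tau=8\tau_*$ in $\lceil4/\varepsilon\rceil$ steps of equal ratio. Four more applications of (3.4), with $\tau=8\tau_*,4\tau_*,2\tau_*,\tau_*$, give a constant $\Lambda$ such that
$$
\Phi(\Lambda k,\tau_*)\le C\delta^4M\tau_*^2=C\delta^2MK^{-2}.
$$
If $\delta^{1/3}/K\le\tau\le\tau_*$, it follows that
$$
\Phi(\Lambda k,\tau)\le C\delta MK^{-3}\tau^{-1}\le CM\tau^2.
$$
By (3.2), $|\{\rho>4\Lambda k\}|\le CM\tau^2$ on $I_\tau$. Replacing $k$ by $k/(4\Lambda)$ and taking $K_1$ large proves (3.1).

The smallest allowed $\tau$ in (3.1) gives $|\{P(t_1)>K\}|\le CMK^{-2-\varepsilon/2}$ for all large $K$. Hence $P(t_1)\in L^2$. $\square$

## 4. Local estimates for weak solutions

We say that the solution is *regular* on an interval $J$ if
$$
\rho\in L^\infty(J\times\mathbb T^2),\qquad u\in L^\infty(J;H^1)\cap L^2(J;W^{1,4}).
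$$
Let $\mathcal O$ be the open set of times that have a neighbourhood on which the solution is regular.

We first construct a comparison velocity starting from an admissible time, which we translate to $0$. Let $\vartheta$ be smooth and concave, with $\vartheta(z)=z$ for $z\le1$ and $\vartheta(z)=2$ for $z\ge3$. For $K\ge1$ put
$$
P_K=K\vartheta(P/K),\qquad Q_K=P-P_K\ge0,\qquad Z=\nu^{-1}\nabla\Delta^{-1}P_K .
$$
Then $|\widetilde{P_K}|\le CP_K$ and $a(Z,\phi)=\int P_K\operatorname{div}\phi$.

Let $\Pi_N$ be the projection onto the Fourier modes with $|\xi|_\infty\le N$. It is bounded on $L^j$, $1<j<\infty$, uniformly in $N$. Let $v=\Pi_Nv$ solve
$$
\Pi_N\big[\rho(v_t+u\cdot\nabla v+\dot Z)\big]=Lv,\qquad v(0)=\Pi_N(u-Z)(0).\tag{4.1}
$$
This is a linear ODE. Its mass matrix is continuous in time. It is also positive definite, because a nonzero trigonometric polynomial vanishes only on a null set. The other coefficients are square integrable in time. So $v$ exists and has $H^1$ coefficients. Set
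$$
U=v+Z,\qquad w=u-U,\qquad B=\|\sqrt\rho\,\dot U\|_2,\qquad\mathcal R=\int\Big(\frac{\rho|w|^2}2+\widehat{Q_K}\Big).
$$

**Lemma 4.1.** *We have $Lv=\Pi_N(\rho\dot U)$ and*
$$
\frac d{dt}a(v,v)+B^2\le2\int\rho|u|^2|\nabla v|^2+2\int\rho|\dot Z|^2,\tag{4.2}
$$
$$
\frac d{dt}\mathcal R+a(w,w)\le B\,\|\sqrt\rho\,(1-\Pi_N)w\|_2-\int Q_K\operatorname{div}U.\tag{4.3}
$$
*The function $\mathcal R$ has a right-continuous representative with no upward jumps, which takes its defining value at $t=0$.*

*Proof.* Test (4.1) with $v_t$ and use $2\dot U\cdot v_t\ge|\dot U|^2-|\dot U-v_t|^2$. This gives (4.2). Next,
$$
\mathcal R=E-\int\widehat{P_K}-\int\rho u\cdot U+\frac12\int\rho|U|^2,
$$
and the last three terms are continuous in time. The energy inequality and Lemma 2.2 yield
$$
\frac d{dt}\mathcal R\le-a(u-Z,w)-\int\rho\dot U\cdot w-\int Q_K\operatorname{div}U.
$$
Since $u-Z=v+w$ and $a(v,w)=-\int\rho\dot U\cdot\Pi_Nw$, we obtain (4.3). $\square$

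**Lemma 4.2.** *Let $t_a$ be admissible and $\mathcal D(t_a)+\|P(t_a)\|_2^2\le Y_0$. There is $T_0=T_0(Y_0)>0$ such that, on $J=(t_a,t_a+T_0)\cap(0,T)$,*
$$
P\in L^\infty L^2\cap L^3L^3,\qquad u\in L^\infty H^1,\qquad\nabla\big(u-\nu^{-1}\nabla\Delta^{-1}P\big)\in L^2L^4.\tag{4.4}
$$

*Proof.* Take $t_a=0$ and $N=\lceil K^\beta\rceil$, where $\frac{\gamma+1}{2\gamma}<\beta<1$. Let $\Theta=\widehat{P_K^2}$. Since $P_K/P$ is a nonincreasing function of $\rho$,
$$
P_K^2\le(2\gamma-1)\Theta\le P^2,\qquad\widehat{Q_K}\le CQ_K .
$$
Define
$$
Y=1+a(v,v)+\int\Theta+C_*K\mathcal R,
$$
where $C_*\ge1$ will be fixed independently of $Y_0$. We work on an interval on which $Y\le Y_1$, where $Y_1\ge Y_0$. In this proof $C$ may depend on $Y_1$, and $o(\cdot)$ refers to $K\to\infty$ with $Y_1$ fixed.

**Step 1. Weighted inequalities.** Split $\rho=\rho^\flat+\rho^\sharp$, where $\rho^\sharp=\rho\mathbf 1_{\{P>3\cdot2^\gamma K\}}$. Then $(\rho^\flat)^\gamma\le CP_K$ and $(\rho^\sharp)^\gamma\le C\widehat{Q_K}$. Hence
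$$
\|\rho^\flat\|_{2\gamma}\le C,\qquad\|\rho^\flat\|_\infty\le CK^{1/\gamma},\qquad\|\rho^\sharp\|_\gamma\le CK^{-1/\gamma}.\tag{4.5}
$$
With $m=4\gamma/(2\gamma-1)\in(2,4)$, Hölder's inequality gives
$$
\int\rho|g|^2\le C\big(\|g\|_m^2+K^{-1/\gamma}\|g\|_{2\gamma'}^2\big).\tag{4.6}
$$
Using the second and third bounds in (4.5), together with $N\le K$, we also get
$$
\int\rho|(1-\Pi_N)\phi|^2\le C\big(K^{1/\gamma}N^{-2}+K^{-1/\gamma}N^{-2/\gamma'}\big)\|\nabla\phi\|_2^2=o(K^{-1})\|\nabla\phi\|_2^2.\tag{4.7}
$$
At $t=0$, the bounds (4.5), and hence (4.7), follow directly from $\|P(0)\|_2^2\le Y_0$. Therefore $Y(0)\le C_1Y_0$ for large $K$, with $C_1\ge1$ independent of $Y_1$.

Elliptic regularity and Bernstein's inequality give
$$
\|\nabla v\|_{4\gamma}\le C\|\Pi_N(\rho\dot U)\|_{m'}\le C\|\rho^\flat\dot U\|_{m'}+CN^{\frac1{2\gamma}}\|\rho^\sharp\dot U\|_{\frac{2\gamma}{\gamma+1}}\le CB .
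$$
Since $4<4\gamma$ and $\|\nabla v\|_2\le C$, there is $\theta<1$ such that
$$
\|\nabla v\|_4^2+\|\nabla v\|_3^3\le CB^{2\theta}.\tag{4.8}
$$

**Step 2. The relative energy.** Where $Q_K>0$ we have $P_K\ge K$. Also $\|\operatorname{div}v\|_\infty\le CN=o(K)$ and $\overline{P_K}\le C$. For large $K$, it follows that
$$
\operatorname{div}U=\operatorname{div}v+\nu^{-1}(P_K-\overline{P_K})\ge0\quad\text{on }\{Q_K>0\}.
$$
Thus (4.3) and (4.7) give
$$
K\frac d{dt}\mathcal R+\frac K2a(w,w)\le o(1)B^2.\tag{4.9}
$$

**Step 3. The right side of (4.2).** By Lemma 2.1, $\|u\|_{H^1}^2\le C(1+\|\nabla w\|_2^2)$. Bernstein's inequality gives $\|\nabla v\|_{4\gamma'}\le CN^{1/(2\gamma)}\|\nabla v\|_4$ and $\|\nabla v\|_4^2\le CN$. So (4.6) and (4.8) imply
$$
\int\rho|u|^2|\nabla v|^2\le C\|u\|_{H^1}^2\|\nabla v\|_4^2\le CB^{2\theta}+o(K)\|\nabla w\|_2^2.\tag{4.10}
$$

In the notation of Lemma 2.3 with $g=P_K$, we have $\nu\dot Z=\mathcal C[U]+\mathcal C[w]$. Since $\|P_K\|_n^2\le CK^{2-4/n}$ for $n>2$, that lemma with $a_2=2$ and (4.6) give
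$$
\int\rho|\mathcal C[w]|^2\le CK^{1/\gamma}\|\nabla w\|_2^2=o(K)\|\nabla w\|_2^2 .
$$

For the other part let $V=P_K+|\nabla U|$ and $\mathcal G=\int V^3$. Then
$$
\mathcal G\le C\int P_K^3+CB^{2\theta},\qquad\int V^j\le C\mathcal G^{j-2}\quad(2\le j\le3).
$$
Take $a_1=a_2=8\gamma/(4\gamma-1)$ in Lemma 2.3. This gives
$$
\|\mathcal C[U]\|_m^2\le C\|V\|_{a_1}^4\le C\mathcal G^{1/\gamma}.
$$
Next take $a_2=(4\gamma-1)/(2\gamma-1)$ and $a_1=a_2/(1-\frac1{2\gamma})$. Since $P_K\le2K$, we have $\|P_K\|_{a_1}\le CK^{1/(2\gamma)}\|P_K\|_{a_2}^{1-1/(2\gamma)}$. Therefore
$$
K^{-1/\gamma}\|\mathcal C[U]\|_{2\gamma'}^2\le C\|V\|_{a_2}^{4-1/\gamma}\le C\mathcal G^{1/\gamma}.
$$
Combining these estimates with (4.2), (4.6) and (4.10), we obtain
$$
\frac d{dt}a(v,v)+B^2\le CB^{2\theta}+C\mathcal G^{1/\gamma}+o(K)\|\nabla w\|_2^2.\tag{4.11}
$$

**Step 4. Closing the estimate.** By (2.3),
$$
\frac d{dt}\int\Theta=-\int P_K^2\Big(\operatorname{div}v+\operatorname{div}w+\frac{P_K-\overline{P_K}}\nu\Big).
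$$
Young's inequality, (4.8) and $P_K\le2K$ give
$$
\frac d{dt}\int\Theta+\frac1{2\nu}\int P_K^3\le C+CB^{2\theta}+C_2K\|\nabla w\|_2^2,\tag{4.12}
$$
where $C_2$ does not depend on $Y_1$. Fix $C_*$ large in terms of $C_2$, and add (4.11), (4.12) and $C_*$ times (4.9). Since $\theta<1$ and $1/\gamma<1$, we find for large $K$ that
$$
\frac d{dt}Y+c\Big(B^2+\int P_K^3+K\|\nabla w\|_2^2\Big)\le C(Y_1).
$$

Take $Y_1=4C_1Y_0$. The function $Y$ is right-continuous and has no upward jumps. Hence $Y\le Y_1$ on an interval of length $T_0(Y_0)$, uniformly for large $K$. On this interval $\nabla w\to0$ in $L^2L^2$. Letting $K\to\infty$ and using (4.8) proves (4.4). $\square$

We next turn (4.4) into an upper bound for the density. For $0<r\le1$ put $S=S_r$ and
$$
\psi=(1-S)\Delta^{-1}\operatorname{div}(\rho u),\qquad\sigma=\rho\,e^{\psi/\nu},
$$
$$
G=\big[u_j,(1-S)\partial_i\partial_j\Delta^{-1}\big](\rho u_i),\qquad h=S(P-\nu\operatorname{div}u)+G .
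$$
By (2.2), the kernel of $(1-S)\partial_i\partial_j\Delta^{-1}$ is bounded off the diagonal by $C|x-y|^{-2}$, uniformly in $r$. Hence
$$
\|G\|_\infty\le C_\alpha\|\rho\|_{4/\alpha}\|u\|_{C^\alpha}^2.\tag{4.13}
$$

**Lemma 4.3.** *Assume (4.4) on an open interval $J$. Then $J\subset\mathcal O$. For $t'<t$ in $J$,*
$$
\|\sigma(t)\|_\infty^{-\gamma}\ge\exp\Big(-\frac\gamma\nu\int_{t'}^t\|h\|_\infty\Big)\Big(\|\sigma(t')\|_\infty^{-\gamma}+\frac{\gamma\theta_0}\nu(t-t')\Big),\tag{4.14}
$$
*where $\theta_0=\exp(-\frac\gamma\nu\sup_{[t',t]}\|\psi\|_\infty)$. Moreover,*
$$
\limsup_{t\downarrow t'}\|\rho(t)\|_\infty\le\|\rho(t')\|_\infty .\tag{4.15}
$$

*Proof.* Constants in this proof may depend on the norms in (4.4).

**Step 1. The equation for $\sigma$.** For $2<c<2\gamma$ we have $\rho u\in L^\infty L^c$. Hence $\psi\in L^\infty W^{1,c}$ and $\|\psi\|_\infty\le Cr^{1-2/c}$. Apply $(1-S)\Delta^{-1}\operatorname{div}$ to the momentum equation. This shows that $\psi_t\in L^\infty L^2$ and
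$$
\dot\psi=(1-S)(\nu\operatorname{div}u-P)+G .
$$
Let $\beta\in C^1[0,\infty)$ be constant for large arguments. Then
$$
\nu\frac d{dt}\int\rho\beta(\sigma)=\int\rho\sigma\beta'(\sigma)(h-P).\tag{4.16}
$$
To justify this, mollify the mass equation in space. The remainder tends to zero in $L^1_{t,x}$ by the commutator lemma of [4], since $\rho,\nabla u\in L^2_{t,x}$. The function $(\rho,\psi)\mapsto\rho\beta(\rho e^{\psi/\nu})$ has bounded first derivatives for bounded $\psi$. The chain rule therefore passes to the limit and gives (4.16).

**Step 2. All finite powers of $\rho$.** Suppose that $\rho\in L^i_{\rm loc}(J;L^i)$ for some $i\ge3\gamma$. This holds for $i=3\gamma$. Put $\eta=(\gamma-1)/2$ and $j=i-2-\eta>1$. Since $u\in L^\infty L^n$ for all $n<\infty$,
$$
\|h\|_{i/(1+\eta)}\le C_{i,r}(1+\|\rho\|_i).
$$
Consequently
$$
\int\rho\sigma^j|h|\le C_{i,r}(1+\|\rho\|_i^{j+2})\in L^1_{\rm loc}(J).
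$$
Use $\beta(\sigma)=n\vartheta(\sigma^j/n)$ in (4.16), multiply by a time cutoff, and let $n\to\infty$. We obtain $\rho\in L^\infty_{\rm loc}(J;L^{j+1})$ and $\rho\in L^{i+\eta}_{\rm loc}(J;L^{i+\eta})$. By induction, $\rho\in L^\infty_{\rm loc}(J;L^j)$ for all $j<\infty$.

Now (4.4) gives $u\in L^2_{\rm loc}(J;W^{1,4})$. By (4.13), $h\in L^1_{\rm loc}(J;L^\infty)$.

**Step 3. The maximum.** We may now take $\beta(\sigma)=\sigma^j$ in (4.16). Put $y_j=(\int\rho\sigma^j)^{1/j}$. Since $P\ge\theta_0\sigma^\gamma$ and $\rho\,dx$ is a probability measure, Jensen's inequality gives
$$
\nu y_j'\le\|h\|_\infty y_j-\theta_0y_j^{1+\gamma}.
$$
Integrate the resulting linear inequality for $y_j^{-\gamma}$ and let $j\to\infty$. This proves (4.14), with the convention $\infty^{-\gamma}=0$. In particular, $\rho$ is locally bounded on $J$. Finally, let $t\downarrow t'$ in (4.14) and then let $r\to0$. This gives (4.15). $\square$

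Almost every time $t_1$ is admissible and $M$-good for some $M$. By Proposition 3.1 and Lemmas 4.2 and 4.3, $\mathcal O$ then contains an interval $(t_1,t_1+T_0)$. Such a $t_1$ either lies in $\mathcal O$ or is the left endpoint of one of its countably many components. Thus
$$
|(0,T)\setminus\mathcal O|=0.\tag{4.17}
$$

The last lemma of this section records how the velocity estimates depend on the upper bound of the density.

**Lemma 4.4.** *Let the solution be regular on $J=[t_a,t_b]$, where $t_a$ is admissible and $|J|\le1$. Suppose that $\rho\le R$ on $J$, with $R\ge1$. Then, for $0<\zeta<1$,*
$$
\operatorname*{ess\,sup}_J\mathcal D+\int_JX\,dt\le C_\zeta R\Big(\mathcal D(t_a)+R^{2\gamma}+R^{2\gamma+1}\!\int_J\mathcal D\,dt\Big)\exp\Big(C_\zeta R^{1+2\zeta}\!\int_J\mathcal D^{1+\zeta}dt\Big).\tag{4.18}
$$

*Proof.* Use (4.1) with a fixed $K\ge R^\gamma$, so that $P_K=P$ and $Q_K=0$. Then $\|\nabla^2v\|_2^2\le CRB^2$. Lemma 2.3 gives $\int\rho|\dot Z|^2\le CR^{2\gamma+1}\mathcal D$. With $n=2+2/\zeta$, the Gagliardo–Nirenberg and Young inequalities yield
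$$
\int\rho|u|^2|\nabla v|^2\le CR\|u\|_n^2\|\nabla v\|_2^{2-4/n}(RB^2)^{2/n}\le\frac14B^2+C_\zeta R^{1+2\zeta}\mathcal D^{1+\zeta}\|\nabla v\|_2^2 .
$$
By (4.2) and Gronwall's inequality, $\sup a(v,v)+R\int_JB^2dt$ is bounded by the right side of (4.18), uniformly in $N$. By (4.3), $\int_J\|\nabla w\|_2^2dt=O(N^{-2})$. Thus $\nabla v\to\nabla(u-Z)$, and the bounds on $\nabla v$ and $\nabla^2v$ pass to the limit. It remains to note that $F=\nu\operatorname{div}(u-Z)$, $\omega=\nabla^\perp\cdot(u-Z)$ and $\|\nabla Z\|_4\le CR^\gamma$. $\square$

## 5. Global $L^\infty$ estimates

We set
$$
C_0=1+2\nu\gamma^{-1}e^{2\gamma+\gamma/\nu}.
$$

**Lemma 5.1.** *Let $K_1$ be large enough. Suppose that $t_1$ is $M$-good, $0<\tau\le\tau_M$ and $[t_1,t_1+\tau]\subset\mathcal O$. Suppose also that*
$$
\|P(t)\|_\infty\le8C_0/\tau\qquad\text{for }t_1+\tau/4\le t\le t_1+\tau .
$$
*Then (1.6) holds, and $\mathcal D\le\tau^{-4}$ a.e. on $J=[t_1+\tau/2,t_1+\tau]$.*

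*Proof.* Put $K=1/\tau\ge K_1$ and $R=(8C_0K)^{1/\gamma}$. Since $M\le K^{1-s}$, (1.5) gives
$$
\int_{t_1}^{t_1+\tau}\mathcal D\,dt\le2K^{-s}=2K^{-1/\gamma-6\varepsilon}.\tag{5.1}
$$

**Step 1. The velocity.** Choose an admissible $t_a\in(t_1+\tau/4,t_1+\tau/2)$ with $\mathcal D(t_a)\le9M$. Take $\zeta=\varepsilon/2$ in Lemma 4.4, and let
$$
y(t)=C_\zeta R^{1+2\zeta}\int_{t_a}^t\mathcal D^{1+\zeta}dt'
$$
be the exponent in (4.18). It is finite and continuous. As long as $y\le1$, the right side of (4.18) is at most $CK^{2+2/\gamma}\le K^4$. Then (5.1) gives
$$
y\le CK^{6\zeta-6\varepsilon}\le\tfrac12 .
$$
By continuity, $y\le1$ up to $t_1+\tau$. Therefore
$$
\operatorname*{ess\,sup}_J\mathcal D+\int_JX\,dt\le K^4.\tag{5.2}
$$
Take $\alpha=\varepsilon/5$ in (2.1). By (5.1), (5.2) and Hölder's inequality,
$$
\mathcal U^2:=\int_J\|u\|_{C^\alpha}^2dt\le CK^{-s(1-2\alpha)+8\alpha}\le CK^{-1/\gamma-4\varepsilon}.\tag{5.3}
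$$

**Step 2. The source $h$.** Choose
$$
r^2=K^{-1-1/\gamma-3\varepsilon}.
$$
By (4.13) and (5.3),
$$
\int_J\|G\|_\infty dt\le CR\,\mathcal U^2\le CK^{-4\varepsilon}.
$$
By (2.2) and (5.1),
$$
\int_J\|S\operatorname{div}u\|_\infty dt\le Cr^{-1}K^{-(1+s)/2}=CK^{-3\varepsilon/2}.
$$
Proposition 3.1 gives $|\{P>K\}|\le CMK^{-2}\le CK^{-1-s}$ on $J$. Hence
$$
\|SP\|_\infty\le K+Cr^{-2}R^\gamma K^{-1-s}\le K+CK^{1-3\varepsilon}.
$$
Since $|J|=1/(2K)$, we conclude that $\int_J\|h\|_\infty dt\le1$ when $K_1$ is large.

**Step 3. The potential $\psi$.** By (2.2),
$$
\psi=-\int_0^{r^2}m_\ell\,d\ell,\qquad m_\ell=e^{\ell\Delta}\operatorname{div}(\rho u).
$$
The momentum equation gives
$$
\partial_tm_\ell=e^{\ell\Delta}\big(\Delta(\nu\operatorname{div}u-P)-\partial_i\partial_j(\rho u_iu_j)\big).
$$
Therefore
$$
\|m_\ell\|_\infty\le C\ell^{-1/2}R\|u\|_\infty,\qquad\|\partial_tm_\ell\|_\infty\le C\ell^{-3/2}\mathcal D^{1/2}+C\ell^{-1}\big(K+R\|u\|_\infty^2\big).
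$$

For $\ell\le r^2$ we have $R\ell\le CK^{-1-3\varepsilon}\le|J|$. So each $t\in J$ lies in an interval $I\subset J$ of length $R\ell$. Comparing $m_\ell(t)$ with its average over $I$, and using (5.1) and (5.3), we find
$$
\|m_\ell(t)\|_\infty\le\frac C\ell\Big(R^{1/2}\mathcal U+R^{1/2}K^{-s/2}+Rr^2K+R\,\mathcal U^2\Big)\le\frac C\ell K^{-2\varepsilon}.
$$
By (5.2), we also have $\|m_\ell(t)\|_\infty\le C\ell^{-3/4}\|\rho u\|_4\le C\ell^{-3/4}K^3$. Use this second bound for $\ell<K^{-16}$ and the first bound otherwise. Then
$$
\sup_J\|\psi\|_\infty\le CK^{-1}+CK^{-2\varepsilon}\log K\le\nu
$$
when $K_1$ is large.

**Step 4. Conclusion.** Apply (4.14) between the endpoints of $J$, and discard the term containing the initial density. Since $\theta_0\ge e^{-\gamma}$ and $\int_J\|h\|_\infty dt\le1$,
$$
\|P(t_1+\tau)\|_\infty\le e^\gamma\|\sigma(t_1+\tau)\|_\infty^\gamma\le\frac{2\nu}{\gamma\tau}e^{2\gamma+\gamma/\nu}\le\frac{C_0}\tau .
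$$
Together with (5.2), this proves the lemma. $\square$

**Proof of Proposition 1.1.** By (4.17), it suffices to consider $M$-good times $t_1\in\mathcal O$. Let $\tau^*$ be the supremum of those $\tau\le\tau_M$ for which
$$
[t_1,t_1+\tau]\subset\mathcal O,\qquad\|P(t_1+\tau')\|_\infty\le2C_0/\tau'\quad\text{for }0<\tau'\le\tau .
$$
The density is bounded near $t_1$, so $\tau^*>0$. Lemma 5.1 applies to every $\tau<\tau^*$. In particular, $\mathcal D+\|P\|_2^2$ is essentially bounded just before $t_1+\tau^*$.

Apply Lemmas 4.2 and 4.3 from an admissible time close to $t_1+\tau^*$. Since $T_0$ depends only on that bound, $t_1+\tau^*\in\mathcal O$. The continuity of $\rho$ in $L^1$ gives $\|P(t_1+\tau^*)\|_\infty\le C_0/\tau^*$. If $\tau^*<\tau_M$, then (4.15) contradicts the definition of $\tau^*$. Thus $\tau^*=\tau_M$, and Lemma 5.1 gives (1.6) for all $\tau\le\tau_M$. $\square$

**Proof of Theorem 1.1.** Choose $s\in(1/\gamma,1)$ with $\gamma(1-s)>q$.

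**Step 1. The density.** Let $\mathcal N_M$ be the set of $t\in(0,T)$ such that $(t-\tau_M/2,t-\tau_M/4)$ contains no $M$-good time of $\mathcal O$. Let $\mathcal B_M$ be the set of points of $(-\tau_M,T)$ that are not $M$-good times of $\mathcal O$. By Lemma 2.1 and (4.17), $|\mathcal B_M|\le C/M$. Fubini's theorem gives
$$
\frac{\tau_M}4|\mathcal N_M|\le\int_{\mathcal B_M}\big|(t_1+\tau_M/4,\,t_1+\tau_M/2)\big|\,dt_1=\frac{\tau_M}4|\mathcal B_M| .
$$
Hence $|\mathcal N_M|\le C/M$. For $t\notin\mathcal N_M$, Proposition 1.1 gives
$$
\|P(t)\|_\infty\le4C_0/\tau_M=CM^{1/(1-s)}.
$$
Since $M\ge2$ is arbitrary, there is $k_0$ such that
$$
\big|\{t\in(0,T):\|\rho(t)\|_\infty>k\}\big|\le Ck^{-\gamma(1-s)}\qquad\text{for all }k\ge k_0 .
$$
This proves (1.7) and the density part of (1.8).

**Step 2. The velocity.** Let $t\notin\mathcal N_M$, with an associated good time $t_1$. The interval of radius $\tau_M/8$ about $t$ lies in $[t_1+\tau_M/8,t_1+\tau_M]$. By (1.6), the integral of $X$ over it is at most $C\tau_M^{-4}$. Cover $J\setminus\mathcal N_M$ by at most $C/\tau_M$ such intervals. Then
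$$
\int_{J\setminus\mathcal N_M}X\,dt\le C\tau_M^{-5},\qquad\big|\{t\in J:X>\tau_M^{-6}\}\big|\le C/M .
$$
Consequently $\int_JX^{\kappa_0}dt\le C$ with $\kappa_0=(1-s)/7$. This gives the bounds on $\nabla F$ and $\nabla\omega$ in (1.8), with $\kappa=2\kappa_0$.

Finally, choose $\alpha>0$ so small that $p/2+p\alpha/\kappa_0\le1$. By (2.1) and Hölder's inequality,
$$
\int_J\|u\|_{C^\alpha}^p\,dt\le C\int_J\mathcal D^{p/2}X^{p\alpha}\,dt\le C .
$$
The proof of Theorem 1.1 is complete. $\square$

## References

[1] R. Coifman, Y. Meyer, On commutators of singular integrals and bilinear singular integrals, *Trans. Amer. Math. Soc.* 212 (1975).

[2] R. Danchin, P. B. Mucha, Compressible Navier–Stokes equations with ripped density, *Comm. Pure Appl. Math.* 76 (2023).

[3] B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier–Stokes equations, *Comm. Partial Differential Equations* 22 (1997).

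[4] R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

[5] J. Fan, X. Huang, M. Lei, Global strong solvability of the two-dimensional compressible Navier–Stokes equations for large initial data, arXiv:2611.29893.

[6] X. Fan, S. Jiang, J. Li, B. Lü, Global dynamics of large smooth solutions to the two-dimensional compressible Navier–Stokes system with Navier-slip boundary conditions, arXiv:2611.20264. See also arXiv:2611.20577 for the periodic and Cauchy problems.

[7] E. Feireisl, *Dynamics of Viscous Compressible Fluids*, Oxford University Press, 2004.

[8] E. Feireisl, B. J. Jin, A. Novotný, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier–Stokes system, *J. Math. Fluid Mech.* 14 (2012).

[9] E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).

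[10] C. Foias, C. Guillopé, R. Temam, New a priori estimates for Navier–Stokes equations in dimension 3, *Comm. Partial Differential Equations* 6 (1981).

[11] B. Haspot, Existence of global strong solutions in critical spaces for barotropic viscous fluids, *Arch. Ration. Mech. Anal.* 202 (2011).

[12] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[13] X. Huang, J. Li, Existence and blowup behavior of global strong solutions to the two-dimensional barotropic compressible Navier–Stokes system with vacuum and large initial data, *J. Math. Pures Appl.* 106 (2016).

[14] J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, *Acta Math.* 63 (1934).

[15] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford University Press, 1998.

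[16] S. Liu, J. Zhang, Global regularity and incompressible limit of 2D compressible Navier–Stokes equations with large bulk viscosity, arXiv preprint, June 2025.

[17] L. Pescatore, A. Violini, Uniqueness of solutions to the 2D compressible Navier–Stokes equations for bounded densities, arXiv:2610.18178.

[18] Y. Sun, Z. Zhang, A blow-up criterion of strong solutions to the 2D compressible Navier–Stokes equations, *Sci. China Math.* 54 (2011).

[19] V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier–Stokes equations for a compressible viscous fluid, *Siberian Math. J.* 36 (1995).

[20] A. Vasseur, Higher derivatives estimate for the 3D Navier–Stokes equation, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 27 (2010).
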